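# Pisier's analyticity conjecture: true for Fourier multipliers, false in general

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Banach spaces are complex. A *symmetric diffusion semigroup* is a strongly continuous semigroup on $L^2(\Omega)$ of positive, unital, selfadjoint operators that are contractive on every $L^p(\Omega)$.

In 1981 Pisier conjectured that such a semigroup is analytic on $L^p(\Omega;X)$, $1<p<\infty$, whenever $X$ is K-convex. He conjectured this even without positivity and unitality. See [Ar2] and [HNVW, Problem P.4]. To my knowledge, the best previous results are the following (see also [X2]).

* Pisier [Pi] proved the conjecture for symmetric diffusion semigroups when $X$ is superreflexive. For all K-convex $X$, he proved it for convolution by symmetric *probability* measures on locally compact *abelian* groups.
* Xu [X1] and Lancien–Le Merdy [LL] proved the respective discrete analogues. These concern *Ritt operators*: power-bounded $T$ with $\sup_n n\|T^n-T^{n-1}\|<\infty$.
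* Arhancet [Ar1, Ar2] treated selfadjoint contractive Fourier multipliers, not necessarily positive, on second countable abelian groups. He assumed that $X$ is isomorphic to an OK-convex operator space $E$, meaning that $S^p(E)$ is K-convex. He deduced this from a theorem on $L^p(\mathrm{VN}(G),E)$ for amenable $G$.

We remove Arhancet's additional hypotheses, extend the result beyond abelian groups, and show that the general conjecture is false.

For a locally compact group $G$, let $\mathcal M(G)$ be the set of complex Radon measures with $\|\mu\|\le1$ and $\mu(A)=\overline{\mu(A^{-1})}$.

**Theorem A.** *Let $G$ be a locally compact group that is abelian or nilpotent of class two. Let $\rho$ be a strongly continuous isometric representation of $G$ on a K-convex space $Y$.*

1. *Every strongly continuous semigroup $T_t=\rho(\mu_t)$ with $\mu_t\in\mathcal M(G)$ is bounded analytic. The angle and bound depend only on a type exponent and type constant of $Y^*$.*
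2. *For every $\mu\in\mathcal M(G)$, the operator $\rho(\mu)^2$ is Ritt.*

*In particular, on any locally compact abelian group $G$, every weak\* continuous semigroup of selfadjoint contractive Fourier multipliers on $L^\infty(G)$ is bounded analytic on $L^p(G;X)$, for every K-convex $X$ and $1<p<\infty$.*

**Theorem B.** *There are a compact metrizable group $G$ and a symmetric diffusion semigroup $(T_t)$ of convolution operators on $G$ with the following property. For every $q>2$ there is a separable reflexive space $X$ of type $2$ and cotype $q$ such that*
$$\|T_t-T_s\|_{L^p(G;X)\to L^p(G;X)}=2\qquad(0\le s<t,\ 1\le p<\infty).$$

Spaces of type 2 are K-convex, and analytic semigroups are norm continuous on $(0,\infty)$. So Theorem B disproves Pisier's conjecture, even in its positive unital form. Also $T_1^2$ is not Ritt, which answers [X1, Problem 22] negatively.

The exponents are optimal. A space of type 2 and cotype 2 is isomorphic to a Hilbert space [Kw], and there the conjecture holds.

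The construction has a further consequence.

**Corollary C.** *For every $q>2$, every sequence of finite connected cubic graphs with girth tending to infinity embeds equi-coarsely into a Banach space of type $2$ and cotype $q$.*

Such sequences can be expanders [Mo]. Thus expanders need not satisfy a Poincaré inequality in spaces of finite cotype. This answers negatively a question of Pisier and Mendel–Naor [MN], listed as open in [Po].

**Origins of the ideas.** The resolvent argument in §2 is Kato's [Ka]. Section 3 adapts to trees the nonreflexive spaces of type 2 of Pisier and Xu [PX], which interpolate between bounded variation and $\ell_\infty$. Our test functions are nilpotent operator versions of the tree kernels $z^{d(v,w)}$ studied by Haagerup and by Pytlik–Szwarc [PS].

**Conventions.** For independent random signs $\varepsilon_i$, write
$$\operatorname{Rad}_X(x_i)=\Big(\mathbb E\Big\|\sum_i\varepsilon_ix_i\Big\|_X^2\Big)^{1/2}.$$
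Type $r$ means $\operatorname{Rad}_X(x_i)\le C(\sum\|x_i\|^r)^{1/r}$. Cotype $q$ means $(\sum\|x_i\|^q)^{1/q}\le C\operatorname{Rad}_X(x_i)$. A prime on an exponent denotes its conjugate.

We use the following standard facts [Pi, HNVW]. K-convexity is equivalent to type $r$ for some $r>1$. It passes to $X^*$ and to $L^p(X)$ for $1<p<\infty$. If $X^*$ has type $q'$, then $X$ has cotype $q$ with the same constant. Conversely, if $X$ is K-convex of cotype $q$, then $X^*$ has type $q'$.

## 2. Proof of Theorem A

Let $Y^*$ have type $r>1$ with constant $\tau$, and put $a_n=2\tau n^{-1/r'}$.

**Lemma 1.** *Let $F$ be a function of independent, finitely valued random variables $\omega_1,\dots,\omega_n$, with values in the unit ball of $Y$. Then for some $i$,*
$$\mathbb E\big\|\mathbb E[F\mid\omega_i]-\mathbb EF\big\|\le a_n.$$

*Proof.* Choose $\eta_i=\eta_i(\omega_i)$ in the unit ball of $Y^*$ norming $\mathbb E[F\mid\omega_i]-\mathbb EF$. By symmetrization, the sum over $i$ of the left sides is
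$$\mathbb E\Big\langle\sum_i(\eta_i-\mathbb E\eta_i),F\Big\rangle\le2\,\mathbb E\Big\|\sum_i\varepsilon_i\eta_i\Big\|\le2\tau n^{1/r}.\qquad\square$$

**Lemma 2.** *Let $U$ be a finitely valued random element of a group of linear isometries of $Y$ in which all commutators are central. Put $S=\mathbb EU$ and $\tilde S=\mathbb E(U^{-1})$. Then for $m,n\ge1$,*
$$\|(I-\tilde SS)S^{m-1+2n}\|\le a_m+2ma_n.$$

*Proof.* Fix $\|x\|\le1$ and put $y=S^{2n}x$. Let $V,U_i,V_i$ be independent copies of $U$, and write $[U,V]=UVU^{-1}V^{-1}$.

Apply Lemma 1 to $U_1V_1\cdots U_nV_nx$, with $\omega_i=(U_i,V_i)$. For some $i$,
$$\mathbb E\|S^{2i-2}UVS^{2n-2i}x-y\|\le a_n.$$
The same holds with $VU$ in place of $UV$. Now $UV=[U,V]VU$, and the isometry $[U,V]$ commutes with $S$. Therefore
$$\mathbb E\|[U,V]y-y\|\le2a_n.\tag{1}$$

Next let $F=U_1\cdots U_my$. Moving $U_i$ to the front gives
$$F=U_i\,U_1\cdots U_{i-1}U_{i+1}\cdots U_m\prod_{j<i}[U_j,U_i]\,y.$$
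By (1), $\mathbb E\|\mathbb E[F\mid U_i]-U_iS^{m-1}y\|\le2ma_n$ for every $i$. Lemma 1 now gives
$$\mathbb E\|US^{m-1}y-S^my\|\le a_m+2ma_n.$$
Apply the isometry $U^{-1}$ inside the norm and use Jensen's inequality. $\square$

*Proof of Theorem A.* Let $S=\rho(\mu)$ with $\mu\in\mathcal M(G)$, and write $d\mu=u\,d|\mu|$ with $|u|=1$. The symmetry of $\mu$ gives
$$(S,S)=\int_G\big(u(g)\rho(g),\,(u(g)\rho(g))^{-1}\big)\,d|\mu|(g).$$
Divide the missing mass $1-\|\mu\|$ equally between $(I,I)$ and $(-I,-I)$. By Hahn–Banach, $(S,S)$ is a strong operator limit of pairs $(\mathbb EU,\mathbb E(U^{-1}))$, with $U$ finitely valued in the group $\{\zeta\rho(g):|\zeta|=1,\ g\in G\}$.

Commutators in this group are central, and multiplication of contractions is jointly strongly continuous. So Lemma 2 holds for $S$, with $\tilde S=S$. Choosing first $m$ and then $n$ large, we obtain $\|(I-S^2)S^k\|\to0$, uniformly in $\mu$.

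Since $T_t=T_{t/2}^2$, there is $n_0=n_0(r,\tau)$ such that
$$\|T_t^{n_0}(I-T_t)\|\le1\qquad(t>0).\tag{2}$$
Telescoping gives $\|T_t^kx-(-1)^kx\|\le k\|(I+T_t)x\|$. Using this for $k=n_0$ and $k=n_0+1$, together with (2), we get
$$\|x\|\le(2n_0+1)\|(I+T_t)x\|.$$

Let $A$ be the generator, let $s\ne0$ be real, and put $t=\pi/|s|$. For $x\in\operatorname{dom}A$,
$$-(I+T_t)x=\int_0^te^{-isv}T_v(A-is)x\,dv.$$
Hence $|s|\,\|x\|\le\pi(2n_0+1)\|(A-is)x\|$.

The spectrum of $A$ lies in the closed left half-plane, and its boundary consists of approximate eigenvalues. So $is$ is in the resolvent set, and $\|s(is-A)^{-1}\|\le\pi(2n_0+1)$. For a contraction semigroup, this is the standard criterion for bounded analyticity [EN, Theorem II.4.6]. This proves part 1.

A power-bounded $T$ is Ritt if $e^{t(T-I)}$ is bounded analytic and $\sigma(T)\subset\{|z|<1\}\cup\{1\}$; see [Ne, Theorem 4.5.4]. For $T=S^2$, the first condition follows from part 1. The second follows from $\|(I-S^2)S^k\|\to0$ and the spectral mapping theorem. This proves part 2.

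Finally, the multipliers in the last assertion are convolutions by measures in $\mathcal M(G)$. The semigroup is weakly continuous on $L^1(G)$, hence strongly continuous there. By Hölder's inequality and density it is strongly continuous on $L^p(G;X)$. Apply part 1 to translations on this K-convex space. $\square$

**Remark.** The proof also recovers the noncommutative theorem of [Ar2]. The transference used there reduces (2) to Schur multipliers $(\varphi_{jk}^t)$ on $S_m^p(E)$. Here $0\le\varphi_{jk}\le1$, and these multipliers are contractive on $M_m$.

For $s>0$, write $\varphi_{jk}^s=\langle\alpha_j,\beta_k\rangle$ with real unit vectors. The multiplier
$$\exp\big(-\tfrac ts(1-\varphi_{jk}^s)\big)=\exp\big(-\tfrac t{2s}|\alpha_j-\beta_k|^2\big)$$
is a Gaussian average of the isometric representation $\rho(\xi)(x_{jk})=(e^{i\langle\alpha_j-\beta_k,\xi\rangle}x_{jk})$ of a Euclidean space (compare [Ar1]). It therefore satisfies (2), with $n_0$ depending only on $S^p(E)$. Now let $s\to0$.

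## 3. An interpolation space on the cubic tree

Fix an integer $R\ge2$. Let $H=\mathbb C^R$ with Euclidean norm $|\cdot|$, and let $B$ be a contraction on $H$ with $B^R=0$. Put $M=2^R$.

**From now on, implicit constants depend only on exponents, and never on $R$, $B$ or the graph.**

Let $\Gamma$ be either the 3-regular tree $\mathcal T$ or a finite connected cubic graph of girth greater than $2R$. An *arc* is an oriented edge, and $\bar e$ is the reverse of $e$. Write $e'\to e$ if $e'$ ends where $e$ starts and $e'\ne\bar e$. Every arc has two predecessors and two successors.

For $H$-valued functions on arcs, let $\|\cdot\|_p$ be the $\ell_p(H)$ norm, and define
$$Nf(e)=B\sum_{e'\to e}f(e'),\qquad D=I-N.$$
Since $N^R=0$, we have $D^{-1}=\sum_{k<R}N^k$. At most one chain $e_0\to\dots\to e_k$ with $k<R$ joins two given arcs. Consequently
$$\|Df\|_1\le3\|f\|_1,\qquad\|f\|_1\le M\|Df\|_1,\qquad\|f\|_\infty\le\|Df\|_1.\tag{3}$$

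Let $A_0$ be $\ell_1(H)$ with the norm $\|Df\|_1$, and let $A_1=\ell_\infty(H)$. Put
$$K(t,f)=\inf_{g\in A_0}\big(\|Dg\|_1+t\|f-g\|_\infty\big),\qquad J(t,f)=\max(\|Df\|_1,t\|f\|_\infty).$$
For $0<\theta<1$, let $Y_\theta(\Gamma,B)=(A_0,A_1)_{\theta,2}$, with norm
$$\|f\|_{Y_\theta}^2=\sum_{n\in\mathbb Z}\big(2^{-n\theta}K(2^n,f)\big)^2.$$

We use three facts from [BL, §§3.3, 3.4, 3.7]. Their constants do not depend on the couple.

* **(I1)** Each $f\in Y_\theta$ is a sum $\sum_{j\in\mathbb Z}f_j$, convergent in $A_0+A_1$, with $\sum_j(2^{-j\theta}J(2^j,f_j))^2\lesssim\|f\|_{Y_\theta}^2$.
* **(I2)** Replacing $A_1$ by the closure of $A_0\cap A_1$ in it, here $c_0(H)$, does not change $Y_\theta$.
* **(I3)** If the intersection of a couple is dense in both spaces, then $(A_0,A_1)_{\theta,2}^*=(A_1^*,A_0^*)_{1-\theta,2}$ with equivalent norms.

Splitting a function $y$ according to whether $|y(e)|>t^{-1/p}\|y\|_p$ gives $y=y'+y''$ with
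$$\|y'\|_1+t\|y''\|_\infty\le2t^{1-1/p}\|y\|_p.\tag{4}$$

The aim of this section is the following result.

**Proposition 3.** *If $2<q\le4$ and $\frac12<\theta<1-\frac1q$, then $Y_\theta(\mathcal T,B)$ has type $2$ and cotype $q$, with constants depending only on $\theta$ and $q$.*

### 3.1 Cutting the tree

Call a finite set $Z$ of edges of $\mathcal T$ *admissible* if every component of $\mathcal T\setminus Z$ is incident with at most three edges of $Z$.

**Lemma 4.**

(a) *Every finite edge set $W$ lies in an admissible set $\widehat W$ with $|\widehat W|\le4|W|$, in such a way that $W\subset W'$ implies $\widehat W\subset\widehat{W'}$.*

(b) *Let $\nu$ be a finitely supported positive measure on the edges, and let $\delta>0$. There is an edge set $W$ with $|W|\le\|\nu\|/\delta$ such that the edges inside each component of $\mathcal T\setminus W$ have total mass at most $3\delta$.*

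*Proof.* (a) The smallest subtree containing $W$ has at most $|W|$ vertices of degree three. Form $\widehat W$ by adding to $W$ all edges at these vertices. This operation is monotone.

Suppose a component is incident with three edges of $\widehat W$. The median of their outer endpoints lies in the component and has degree three in the subtree. So the component is that single vertex, and it is incident with exactly three edges.

(b) Root the tree. The *branch* of an edge consists of that edge and all edges below it. While some branch has mass greater than $\delta$, choose such a branch whose two child branches each have mass at most $\delta$. Put its top edge into $W$, and reset the mass of the branch to zero.

There are at most $\|\nu\|/\delta$ steps. The component immediately below a chosen edge has original mass at most $2\delta$. The root component has mass at most $3\delta$. $\square$

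Let $Z$ be admissible, and let $\vec Z$ be its set of arcs. Let $Q$ be multiplication by the indicator of the complement of $\vec Z$. Define
$$L=(I-QN)^{-1}=\sum_{k<R}(QN)^k,\qquad P=L(I-Q).$$
If $y$ is supported on $\vec Z$, then $Ly$ is the unique function that equals $y$ on $\vec Z$ and satisfies $DLy=0$ off $\vec Z$. Also
$$f-Pf=LQDf.\tag{5}$$

**Lemma 5.** *If $y$ is supported on $\vec Z$, then*
$$K(t,Ly)\lesssim\min(\|y\|_1,\ t^{3/4}\|y\|_4).\tag{6}$$
*The function $f-Pf$ vanishes on $\vec Z$. For an arc $e$ inside a component $C$ of $\mathcal T\setminus Z$,*
$$|(f-Pf)(e)|\le\min\Big(4\|f\|_\infty,\ \sum_{e'\text{ inside }C}|Df(e')|\Big).\tag{7}$$

*Proof.* For any function $a$, the value $La(e)$ is the sum of $B^ka(e_0)$ over chains $e_0\to\dots\to e_k=e$ with $e_1,\dots,e_k\notin\vec Z$. Each $e_0$ contributes at most once. If $e$ is inside $C$, then $e_0$ is either inside $C$ or one of the at most three arcs entering $C$. This gives $\|Ly\|_\infty\le3\|y\|_\infty$. Together with (5), it also gives (7).

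Suppose $y$ is supported on a single arc $e_0$ entering $C$. Then $DLy$ is supported on $e_0$ and the arcs leaving $C$, and each of its values has norm at most $|y(e_0)|$. By linearity, $\|DLy\|_1\le4\|y\|_1$ for every $y$ supported on $\vec Z$. These two bounds and (4) give (6). $\square$

### 3.2 Random sums

**Lemma 6.** *Let $1<r\le2$. Put $w(l)=2^{l/r'}$ for $l\ge0$, and $w(l)=2^{3l/4}$ for $l<0$. For finitely many $f_i\in A_0$ and all $j,n\in\mathbb Z$,*
$$\Big(\mathbb E\,K\Big(2^n,\sum_i\varepsilon_if_i\Big)^2\Big)^{1/2}\lesssim w(n-j)\Big(\sum_iJ(2^j,f_i)^r\Big)^{1/r}.$$

*Proof.* By density we may assume that the $f_i$ are finitely supported. Put $c_i=2^{-j}J(2^j,f_i)$ and normalize so that $\sum_i c_i^r=1$. Then $\|f_i\|_\infty\le c_i$ and $\|Df_i\|_1\le2^jc_i$. Define a measure on edges by
$$\nu(\{e,\bar e\})=\sum_ic_i^{r-1}\big(|Df_i(e)|+|Df_i(\bar e)|\big).$$
Its total mass is at most $2^j$.

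For $k\ge j$, let $W_k$ be given by Lemma 4(b) with $\delta=2^{j-k}$. Let $Z_k$ be the admissible set that Lemma 4(a) associates with $W_j\cup\dots\cup W_k$. The sets $Z_k$ increase, $|Z_k|\le2^{k+3}$, and each component of $\mathcal T\setminus Z_k$ has mass at most $3\cdot2^{j-k}$.

Let $L_k,P_k$ be the operators associated with $Z_k$, and put $P_{j-1}=0$. For every arc $e$ and every $k\ge j-1$,
$$\sum_i|(f_i-P_kf_i)(e)|^r\le12\cdot2^{j-k}.\tag{8}$$
For $k\ge j$, this follows by using the first bound in (7) to the power $r-1$ and the second to the power one. For $k=j-1$ it follows from the normalization.

Put $f=\sum_i\varepsilon_if_i$. For large $k$, the set $Z_k$ contains the support of $\nu$, and so $P_kf=f$ by (5). Let $y_k$ be the restriction of $f-P_{k-1}f$ to $\vec Z_k$. The uniqueness property of $L_k$ gives $P_kf-P_{k-1}f=L_ky_k$. Hence
$$f=\sum_{k\ge j}L_ky_k,$$
and this sum is finite.

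In a Hilbert space,
$$\Big(\mathbb E\Big|\sum_i\varepsilon_ih_i\Big|^4\Big)^{1/4}\le3^{1/4}\Big(\sum_i|h_i|^2\Big)^{1/2}\le3^{1/4}\Big(\sum_i|h_i|^r\Big)^{1/r}.$$
By (8), each coordinate of $y_k$ therefore has $L^4$ norm $\lesssim2^{(j-k)/r}$. The set $\vec Z_k$ does not depend on the signs and has $\lesssim2^k$ elements. So (6) yields
$$\big(\mathbb E\,K(2^n,f)^2\big)^{1/2}\lesssim\sum_{k\ge j}2^{(j-k)/r}\min\big(2^k,\ 2^{3n/4+k/4}\big).$$

Since $\frac14<\frac1r<1$, the terms increase geometrically for $k\le n$ and decrease geometrically for $k\ge n$. The sum is thus comparable to its term at $k=\max(j,n)$, which equals $2^jw(n-j)$. $\square$

*Proof of Proposition 3.* We first show that
$$Y_\theta(\mathcal T,B)\text{ has type }r\quad\text{whenever }1<r\le2\text{ and }1/r'<\theta<3/4.\tag{9}$$
Decompose $f_i=\sum_jf_{ij}$ as in (I1), and put $b_{ij}=2^{-j\theta}J(2^j,f_{ij})$. By Lemma 6,
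$$2^{-n\theta}\Big(\mathbb E\,K\Big(2^n,\sum_i\varepsilon_if_i\Big)^2\Big)^{1/2}\lesssim\sum_j2^{-(n-j)\theta}w(n-j)\Big(\sum_ib_{ij}^r\Big)^{1/r}.$$
The sequence $2^{-l\theta}w(l)$ is summable over $\mathbb Z$. Young's inequality, followed by Minkowski's inequality with $r\le2$, gives
$$\operatorname{Rad}_{Y_\theta}(f_i)\lesssim\Big(\sum_j\Big(\sum_ib_{ij}^r\Big)^{2/r}\Big)^{1/2}\le\Big(\sum_i\Big(\sum_jb_{ij}^2\Big)^{r/2}\Big)^{1/r}\lesssim\Big(\sum_i\|f_i\|_{Y_\theta}^r\Big)^{1/r}.$$
This proves (9). Taking $r=2$ gives type 2.

For cotype, use the bilinear pairing of coordinates. The dual norms of $c_0(H)$ and $A_0$ are $\|a\|_1$ and $\|(D^{\mathsf T})^{-1}a\|_\infty$. In the variable $g=(D^{\mathsf T})^{-1}a$, they become $\|D^{\mathsf T}g\|_1$ and $\|g\|_\infty$. Reversing all arcs turns $D^{\mathsf T}$ into the operator $D$ built from $B^{\mathsf T}$.

By (I2) and (I3), $Y_\theta(\mathcal T,B)^*$ is therefore uniformly isomorphic to $Y_{1-\theta}(\mathcal T,B^{\mathsf T})$. Since $1/q<1-\theta<3/4$, this space has type $q'$ by (9). So $Y_\theta(\mathcal T,B)$ has cotype $q$. $\square$

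## 4. From the tree to finite graphs

It suffices to prove Theorem B and Corollary C for $q\le4$. Fix exponents
$$2<q_0<q\le4,\qquad1-1/q_0<\theta<1-1/q.$$
Put
$$\kappa=\lceil M^{2q_0/(q_0-2)}\rceil,\qquad g(R)=3\kappa\,2^{M+1}.$$

Let $\Gamma$ be a finite connected cubic graph of girth greater than $g(R)$, and write $Y=Y_\theta(\Gamma,B)$. Define $X(\Gamma,B)$ by the norm
$$\|f\|_X^2=\|f\|_Y^2+M^{-2}\|f\|_2^2.$$

By (3), we have $\|f\|_\infty\le K(1,f)$, $K(t,f)\le\min(1,t)\|Df\|_1$, and $\|f\|_2\le M\|Df\|_1$. Thus
$$\|f\|_\infty\le\|f\|_X\lesssim\|Df\|_1.\tag{10}$$
By (3) and (4), $K(t,f)\lesssim\min(t,t^{1-1/q_0})\|f\|_{q_0}$. Since $\theta>1-1/q_0$, it follows that
$$\|f\|_Y\lesssim\|f\|_{q_0}.\tag{11}$$

**Proposition 7.** *The space $X(\Gamma,B)$ has type $2$ and cotype $q$, with constants depending only on $q_0,q,\theta$.*

The idea is that the large coordinates of a family of vectors lie in a forest, where Proposition 3 applies. The remaining coordinates are controlled by (11) and the Hilbertian term in the norm.

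*Proof.* Given finitely many $f_i$, put
$$\sigma(e)=\Big(\sum_i|f_i(e)|^2\Big)^{1/2},\qquad a=M^{-1}\|\sigma\|_2.$$
Let $\Sigma$ consist of $\kappa$ arcs on which $\sigma$ is largest. Off $\Sigma$ we have $\sigma\le\kappa^{-1/2}\|\sigma\|_2$. Hence
$$\|\sigma1_{\Sigma^c}\|_{q_0}\le\kappa^{1/q_0-1/2}\|\sigma\|_2\le a.\tag{12}$$
Let $V_0$ be the set of starting vertices of arcs in $\Sigma$, and put
$$\chi(v)=\big(1-d(v,V_0)/M\big)_+.$$
A function on vertices acts on arcs through their starting vertices. Split
$$f_i=f_i'+f_i'',\qquad f_i'=\chi^2f_i,\qquad f_i''=(1-\chi^2)f_i.$$

*The part $f_i''$.* We have $|f_i''|\le|f_i|1_{\Sigma^c}$. Use (11), (12), the fourth-moment inequality from Lemma 6, and $2<q_0<q\le4$. They give
$$\operatorname{Rad}_Y(f_i'')\lesssim a,\qquad\Big(\sum_i\|f_i''\|_Y^q\Big)^{1/q}\lesssim\Big(\sum_i\|f_i''\|_{q_0}^{q_0}\Big)^{1/q_0}\le a.\tag{13}$$

*The part $f_i'$.* Let $\psi$ be any $1/M$-Lipschitz function from the vertices of $\Gamma$ or $\mathcal T$ to $[0,1]$. Then
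$$D(\psi f)(e)=\psi(e)Df(e)+B\sum_{e'\to e}\big(\psi(e)-\psi(e')\big)f(e').$$
By (3),
$$\|D(\psi f)\|_1\le\|Df\|_1+\frac2M\|f\|_1\le3\|Df\|_1.\tag{14}$$

The set $V_1=\{v:d(v,V_0)\le M+1\}$ has at most $g(R)$ vertices, so it induces a forest in $\Gamma$. Identify this forest with a subgraph of $\mathcal T$. Every vertex within distance $M$ of $V_0$ has the same three neighbours in both graphs.

It follows that $\chi$, extended by zero, is $1/M$-Lipschitz on $\mathcal T$. Moreover, for a function supported on the arcs where $\chi>0$, its image under $D$ is the same in both graphs.

Let $\alpha$ multiply a function on the arcs of $\Gamma$ by $\chi$ and view the result on $\mathcal T$. Let $\beta$ do the same from $\mathcal T$ to $\Gamma$. Both maps are contractive for $\|\cdot\|_\infty$. By (14), both have norm at most 3 between the spaces $A_0$. Therefore
$$\alpha:Y\to Y_\theta(\mathcal T,B),\qquad\beta:Y_\theta(\mathcal T,B)\to Y$$
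have norm at most 3. Since $f_i'=\beta\alpha f_i$, Proposition 3 gives
$$\operatorname{Rad}_Y(f_i')\lesssim\Big(\sum_i\|f_i\|_Y^2\Big)^{1/2},\qquad\Big(\sum_i\|f_i'\|_Y^q\Big)^{1/q}\lesssim\operatorname{Rad}_Y(f_i).\tag{15}$$

*Conclusion.* Combining (13) and (15), we obtain
$$\operatorname{Rad}_X(f_i)^2=\operatorname{Rad}_Y(f_i)^2+a^2\lesssim\sum_i\|f_i\|_Y^2+a^2=\sum_i\|f_i\|_X^2$$
and
$$\Big(\sum_i\|f_i\|_X^q\Big)^{1/q}\le\Big(\sum_i\|f_i\|_Y^q\Big)^{1/q}+a\lesssim\operatorname{Rad}_Y(f_i)+a\lesssim\operatorname{Rad}_X(f_i).\qquad\square$$

## 5. Proof of Theorem B

### 5.1 Test functions

Let $u_1,\dots,u_R$ be the standard basis of $H$. From now on $B=B_R$ is the truncated shift: $Bu_k=u_{k+1}$ for $k<R$, and $Bu_R=0$.

For $|\lambda|=1$, put $h=R^{-1/2}\sum_k\lambda^{-k}u_k$. With the inner product linear in its first variable,
$$\langle B^dh,h\rangle=\lambda^d(1-d/R)_+\qquad(d\ge0).$$

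Let $\Gamma$ be as in §4, and let $O(v)$ be the set of three arcs starting at $v$. Define vectors and functionals on $X(\Gamma,B)$ by
$$F(v)=D^{-1}(1_{O(v)}h),\qquad\phi_w(f)=\sum_{e\in O(w)}\Big\langle\tfrac12f(e)-\tfrac16Df(e),\,h\Big\rangle.$$
By (10) and $\|Df\|_\infty\le3\|f\|_\infty$, we have $\|F(v)\|_X\lesssim1$ and $\|\phi_w\|\le3$.

A non-backtracking walk of length less than $R$ from $v$ to $w$ must be the unique geodesic. It has two non-backtracking continuations if $v\ne w$, and three if $v=w$. Hence
$$\sum_{e\in O(w)}F(v)(e)=2B^{d(v,w)}h+1_{v=w}\,h,\qquad\sum_{e\in O(w)}DF(v)(e)=3\cdot1_{v=w}\,h.$$
It follows that
$$\phi_w(F(v))=\lambda^{d(v,w)}\big(1-d(v,w)/R\big)_+.\tag{16}$$

### 5.2 The semigroup and the space

The group $\mathbb Z/2*\mathbb Z/2*\mathbb Z/2$ is residually finite. So for each $m\ge2$ it has a finite quotient $\Lambda_m$ whose Cayley graph $\Gamma_m$ is cubic of girth greater than $m$. Let $\gamma_m$ be the uniform probability on the three generating involutions. Define
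$$G=\prod_{n\ge1,\ m\ge2}\Lambda_m,\qquad\mu_t=\bigotimes_{n\ge1,\ m\ge2}\exp\big(3nt(\gamma_m-\delta_1)\big),$$
where the exponentials are taken with respect to convolution. Put
$$T_tf(x)=\int_Gf(xy)\,d\mu_t(y).$$

The $\mu_t$ are symmetric probability measures and form a convolution semigroup. Strong continuity follows from the density of functions of finitely many coordinates. On the coordinate $(n,m)$, the semigroup is the simple random walk on $\Gamma_m$ with jump rate $3n$. Neither $G$ nor $(T_t)$ depends on $q$.

Let
$$X=\Big(\bigoplus_{R\ge2}X(\Gamma_{g(R)},B_R)\Big)_{\ell_2}.$$
The summands are finite-dimensional, so $X$ is separable and reflexive. By Proposition 7 and Minkowski's inequality, it has type 2 and cotype $q$.

### 5.3 The lower bound

Let $T=\sum_lc_lT_{t_l}$ be a finite linear combination, acting on $L^p(G;X)$. Fix $n$, $R$ and $\lambda$. Regard the function $F$ of §5.1 as an $X$-valued function of the coordinate $(n,g(R))$. Then
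$$\Big|\frac1{|\Lambda_{g(R)}|}\sum_w\phi_w\big((TF)(w)\big)\Big|\le C\|T\|,$$
where $C$ depends only on the exponents fixed in §4.

Let $d_t^R$ be the distance from its starting point, at time $t$, of the rate-one walk on $\Gamma_{g(R)}$. By (16), the last inequality reads
$$\Big|\sum_lc_l\,\mathbb E\Big[\lambda^{d^R_{3nt_l}}\big(1-d^R_{3nt_l}/R\big)_+\Big]\Big|\le C\|T\|.$$

Let $d_t$ be the corresponding distance on $\mathcal T$. Lifting the walk to $\mathcal T$, we have $d_t^R=d_t$ as long as fewer than $R$ jumps have occurred. Letting $R\to\infty$ gives
$$\Big|\sum_lc_l\,\mathbb E\lambda^{d_{3nt_l}}\Big|\le C\|T\|.$$

Away from the starting vertex, a jump increases $d_t$ with probability $2/3$ and decreases it with probability $1/3$. By transience and the law of large numbers, $d_t/t\to1/3$ almost surely. Take $\lambda=e^{i\xi/n}$ and let $n\to\infty$. We obtain
$$\Big|\sum_lc_le^{i\xi t_l}\Big|\le C\Big\|\sum_lc_lT_{t_l}\Big\|\qquad(\xi\in\mathbb R).$$

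Apply this to $(T_t-T_s)^k$ with $\xi=\pi/(t-s)$. It gives $2^k\le C\|T_t-T_s\|^k$ for every $k$, so $\|T_t-T_s\|\ge2$. The reverse inequality holds because $T_t$ and $T_s$ are contractions. $\square$

## 6. Proof of Corollary C

Take $\lambda=1$ in §5.1, so that $|h-Bh|=R^{-1/2}$. Let $\bar F_R(v)$ be the image of $F(v)$ in the quotient of $X(\Gamma,B_R)$ by the subspace
$$\mathcal A=\{f:f(\bar e)=-f(e)\text{ for all }e\}.$$

Let $e$ be an arc from $v$ to $w$. Directly from the definition of $D$,
$$D\big(F(v)-F(w)-(1_{\{e\}}-1_{\{\bar e\}})h\big)=\big(1_{O(v)\setminus\{e\}}-1_{O(w)\setminus\{\bar e\}}\big)(h-Bh).$$
The right side has $\ell_1$ norm $4R^{-1/2}$. By (10), $\bar F_R$ has Lipschitz constant $\lesssim R^{-1/2}$.

Now suppose $d(v,w)>R$, and choose $e\in O(v)$. The functional $f\mapsto\langle f(e)+f(\bar e),h\rangle$ has norm at most 2. It vanishes on $\mathcal A$ and at $F(w)$, and it equals 1 at $F(v)$. Hence
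$$\|\bar F_R(v)-\bar F_R(w)\|\ge\tfrac12.$$

Let $\Gamma^{(n)}$ be the given graphs. Choose integers $m(n)\ge0$ tending to infinity such that $\Gamma^{(n)}$ has girth greater than $g(4^k)$ for $1\le k\le m(n)$. Define
$$\Phi_n=(\bar F_{4^k})_{1\le k\le m(n)},$$
with values in the $\ell_2$-sum of all these quotient spaces.

The target is a quotient of a space of type 2 and cotype $q$, so it has type 2. Its dual is a subspace of a space of type $q'$, so it also has cotype $q$.

The maps $\Phi_n$ are uniformly Lipschitz, because $\sum_k4^{-k}<\infty$. If $m\le m(n)$ and $d(v,w)>4^m$, then $\|\Phi_n(v)-\Phi_n(w)\|\ge\sqrt m/2$. Only finitely many of the graphs have $m(n)<m$, and their diameters are bounded. Thus image distances tend to infinity with graph distances, uniformly in $n$. $\square$

## References

[Ar1] C. Arhancet, *On a conjecture of Pisier on the analyticity of semigroups*, arXiv:1403.6737.

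[Ar2] C. Arhancet, *On analyticity of semigroups on Bochner spaces and on vector-valued noncommutative $L^p$-spaces*, arXiv:1807.00875.

[BL] J. Bergh and J. Löfström, *Interpolation Spaces*, Springer, 1976.

[EN] K.-J. Engel and R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[HNVW] T. Hytönen, J. van Neerven, M. Veraar and L. Weis, *Analysis in Banach Spaces II*, Springer, 2017.

[Ka] T. Kato, *A characterization of holomorphic semigroups*, Proc. Amer. Math. Soc. 25 (1970).

[Kw] S. Kwapień, *Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients*, Studia Math. 44 (1972).

[LL] F. Lancien and C. Le Merdy, *The Ritt property of subordinated operators in the group case*, arXiv:1707.04387.

[MN] M. Mendel and A. Naor, *Nonlinear spectral calculus and super-expanders*, Publ. Math. IHÉS 119 (2014).

[Mo] M. Morgenstern, *Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$*, J. Combin. Theory Ser. B 62 (1994).

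[Ne] O. Nevanlinna, *Convergence of Iterations for Linear Equations*, Birkhäuser, 1993.

[Pi] G. Pisier, *Holomorphic semi-groups and the geometry of Banach spaces*, Ann. of Math. 115 (1982).

[PX] G. Pisier and Q. Xu, *Random series in the real interpolation spaces between the spaces $v_p$*, Lecture Notes in Math. 1267, Springer, 1987.

[Po] A. R. Polavarapu, *Linear cotype bounds for nonlinear spectral gaps of scalar expanders*, arXiv:2611.05649.

[PS] T. Pytlik and R. Szwarc, *An analytic family of uniformly bounded representations of free groups*, Acta Math. 157 (1986).

[X1] Q. Xu, *Vector-valued Littlewood–Paley–Stein theory for semigroups II*, arXiv:1803.05107.

[X2] Q. Xu, *Holomorphic functional calculus and vector-valued Littlewood–Paley–Stein theory for semigroups*, J. Eur. Math. Soc. 27 (2025).
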